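\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\vep}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\title{Analytic linearization of generalized interval exchange transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize analytic linearizability for generalized interval exchange transformations of any genus. Let $T$ be a piecewise real-analytic map topologically conjugate to an interval exchange of Roth type, a full measure condition. We prove that four properties are equivalent: the conjugacy is a $C^\infty$-diffeomorphism; it is a real-analytic diffeomorphism; the analytic continuations of the branches of $T$ commute; these continuations create no limit cycle. The map $T$ need not be close to a linear one. The last three properties are equivalent for every uniquely ergodic interval exchange satisfying Keane's condition whose translation vector is Diophantine. In the first property, $C^\infty$ cannot be replaced by any finite smoothness. As a by-product, we show that for typical analytic flows with simple saddles, smooth invariant area forms and smooth solutions of cohomological equations with analytic data are analytic.
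\end{abstract}

\maketitle

\section{Introduction}
Let $T_0$ be an irreducible interval exchange transformation (IET) of $I=[0,1]$, which translates $d\geq2$ intervals $I_\alpha$, $\alpha\in\A$, by the numbers $w_\alpha$. An \emph{analytic generalized interval exchange transformation} (analytic GIET) $T$ exchanges subintervals $J_\alpha$ of a compact interval $J$ by increasing maps $T_\alpha$, called its \emph{branches}, each of which extends to a real-analytic diffeomorphism of a neighbourhood of the closed interval $J_\alpha$ onto its image. We say that an increasing homeomorphism $h:I\to J$ \emph{linearizes} $T$ if $h(I_\alpha)=J_\alpha$ and
\begin{equation}\label{eq:conj}
T_\alpha(h(x))=h(x+w_\alpha)\quad\text{for }x\in I_\alpha,\ \alpha\in\A.
\end{equation}
The main goal of this article is to determine when $h$ is real-analytic.

For analytic circle diffeomorphisms this is a classical problem. Arnold \cite{Ar1} solved it near Diophantine rotations. Herman \cite{He1} obtained a global solution for almost every rotation number, and Yoccoz extended it to all Diophantine numbers \cite{Yo1} and later found the optimal condition \cite{Yo2}.

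In \cite{MMY2}, Marmi, Moussa and Yoccoz asked how much of this theory survives for interval exchanges, that is, on surfaces of genus $g\geq2$. Following the solution of the cohomological equation in \cite{Fo,MMY1}, they described the local $C^r$-conjugacy class of a typical IET for each finite $r\geq2$. Local $C^1$-conjugacy classes of IETs of periodic type were described by Ghazouani \cite{Gh}. Ghazouani and Ulcigrai proved global $C^1$-rigidity in genus two \cite{GU1} and H\"older continuity of the derivative of the conjugacy \cite{GU2}. Analytic GIETs were considered in an unpublished work of de la Llave and Gutierrez (see \cite[\S1.1]{MMY2}) and recently by Goncharuk, Gorbovickis and Yampolsky \cite{GGY}. The latter authors proved hyperbolicity of renormalization for a class of IETs of bounded type and obtained conjugacies of class $C^{1+\kappa}$.

All these conjugacies have finite smoothness, and to our knowledge the analytic problem has remained open in every genus $g\geq2$. The difficulty is that the codimension found in \cite{MMY2} grows linearly with $r$, so infinitely many obstructions have to be controlled together. We show that for analytic maps they amount to a single functional condition.

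\subsection{Commuting branches, limit cycles and the main results}
For small $\vep>0$, let $J^\vep_\alpha$ be the open $\vep$-neighbourhood of $J_\alpha$. The diffeomorphisms $T_\alpha:J^\vep_\alpha\to T_\alpha(J^\vep_\alpha)$ and their inverses are called \emph{letters}. An \emph{$\vep$-word} is a finite composition of letters. Its domain is an open interval, possibly empty. A word is \emph{balanced} if, for each $\alpha$, it contains $T_\alpha$ and $T_\alpha^{-1}$ equally often.

We say that \emph{the branches of $T$ commute} if, for some $\vep>0$, every balanced $\vep$-word is the identity on its domain. An \emph{$\vep$-limit cycle} is an isolated fixed point of an $\vep$-word. We call the translation vector of $T_0$ \emph{Diophantine} if there are $c,\tau>0$ such that
\begin{equation}\label{DC}\tag{DC}
\max_{\alpha\in\A}|e^{i\xi w_\alpha}-1|\geq c\,\xi^{-\tau}\quad\text{for all }\xi\geq2\pi.
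\end{equation}
This holds, for instance, whenever some ratio $w_\alpha/w_\beta$ is a Diophantine number.

\begin{theorem}[linearization criterion]\label{thm:main1}
Let $T_0$ be a uniquely ergodic IET satisfying Keane's condition and \eqref{DC}. Let $T$ be an analytic GIET linearized by a homeomorphism $h$. Then the following are equivalent:
\begin{itemize}
\item[(i)] $h$ is a real-analytic diffeomorphism;
\item[(ii)] the branches of $T$ commute;
\item[(iii)] for some $\vep>0$, the map $T$ has no $\vep$-limit cycle.
\end{itemize}
\end{theorem}

The second result concerns \emph{tame} IETs, for which the cohomological equation satisfies an a priori estimate with a finite loss of derivatives (see Section~\ref{sec:DC}). Every IET of Roth type is tame, and hence so is almost every IET.

\begin{theorem}[analytic regularity]\label{thm:main2}
Let $T_0$ be a tame IET. If an analytic GIET is linearized by a $C^\infty$-diffeomorphism $h$, then $h$ is real-analytic.
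\end{theorem}

\begin{theorem}[optimality]\label{thm:main3}
For almost every IET $T_0$ and every $m\geq1$, there is an analytic GIET linearized by a $C^m$-diffeomorphism which is not of class $C^\infty$.
\end{theorem}

IETs of Roth type satisfy the assumptions of both Theorems~\ref{thm:main1} and~\ref{thm:main2}. For them, $C^\infty$-linearizability is therefore equivalent to each of (i)--(iii). An analytic circle diffeomorphism, cut at a point, has commuting branches, so Theorem~\ref{thm:main1} extends the analytic Herman--Yoccoz theorem for Diophantine rotation numbers to every genus. Condition (iii) is in the spirit of Arnold's idea that nearby periodic orbits are the obstruction to linearization \cite{Ar2}. Here these orbits are real, and they appear just beyond the discontinuities.

The criterion takes a simple form when the branches are defined globally.

\begin{corollary}\label{cor:global}
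Let $T_0$ be of Roth type and let $T$ be an analytic GIET linearized by a homeomorphism $h$. Suppose that every branch extends to a real-analytic map $\R\to\R$. If $h$ is a $C^\infty$-diffeomorphism, then
\begin{equation}\label{eq:comm}
T_\alpha\circ T_\beta=T_\beta\circ T_\alpha\quad\text{on $\R$, for all }\alpha,\beta\in\A.
\end{equation}
Conversely, if the extensions are diffeomorphisms of $\R$ satisfying \eqref{eq:comm}, then $h$ is a real-analytic diffeomorphism.
\end{corollary}

\subsection{Cohomological equations and flows on surfaces}
For a function $u$ on $I$, let $\Delta u$ be the function on $\sqcup_{\alpha}I_\alpha$ equal to $u(x+w_\alpha)-u(x)$ on $I_\alpha$. A function on $\sqcup_\alpha I_\alpha$ is \emph{piecewise analytic} if each of its pieces extends analytically to a neighbourhood of the closed interval $I_\alpha$.

Fr\k{a}czek and Kim \cite{FK} constructed invariant distributions $\mathfrak f_{\bar t}$, $\bar t\in\mathscr{TF}$, which govern the H\"older regularity of solutions of $\Delta u=\varphi$. They are defined under a full measure condition on $T_0$, called FFDC. It turns out that there is no further obstruction in the analytic category.

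\begin{theorem}\label{thm:linear}
Let $\varphi$ be piecewise analytic. If $T_0$ is tame, then every solution $u\in C^\infty(I)$ of $\Delta u=\varphi$ is real-analytic. If $T_0$ satisfies the FFDC, then a real-analytic solution exists if and only if $\mathfrak f_{\bar t}(\varphi)=0$ for all $\bar t\in\mathscr{TF}$.
\end{theorem}

Next, let $M$ be a closed connected oriented real-analytic surface. Let $X$ be a real-analytic vector field on $M$ preserving a $C^\infty$ area form $\omega$. Assume that all zeros of $X$ are non-degenerate saddles and that there are no saddle connections. Let $J$ be a compact analytic transversal arc whose interior meets every non-stationary orbit. In the coordinate obtained by integrating $\imath_X\omega$ along $J$, normalized to total length one, the first return map is an IET. Its length data are typically of Roth type.

\begin{theorem}\label{thm:flow}
If this IET is tame, then $\omega$ is real-analytic. Moreover, if $f$ is real-analytic on $M$ and $u\in C^\infty(M)$ satisfies $Xu=f$, then $u$ is real-analytic.
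\end{theorem}

\subsection{A doubling scheme for jets}
The proof of Theorem~\ref{thm:main2} does not construct a conjugacy, so it never has to remove obstructions. Instead, it estimates the Taylor coefficients of the given conjugacy simultaneously at all points. After a change of unknown, the coefficients of orders $n+1,\ldots,2n$ satisfy linear cohomological equations whose data involve only the coefficients of order at most $n$. A single estimate of finite order thus nearly doubles the number of coefficients under control, at a cost polynomial in $n$. The change of unknown and the doubling are borrowed from Newton's method in small divisor theory, see \cite{Mo1}. Here they act on jets, and no Fourier analysis is needed.

For Theorem~\ref{thm:main1}, we find a measure invariant under the extended branches, using arguments in the tradition of Sacksteder \cite{Sa} and Plante \cite{Pl}. At a deep level of Rauzy--Veech induction, the branches can then be glued into commuting circle diffeomorphisms, as in the theory of commuting pairs \cite{La}. This allows us to apply the solution by Fayad and Khanin \cite{FaKh} of a problem of Moser \cite{Mo2}. Theorem~\ref{thm:main3} combines Herman's Schwarzian derivative trick \cite{He2,MMY2} with the polynomial correction operators of \cite{FK}.

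\subsection{Structure of the paper}
In \S\ref{sec:IET}, we fix notation for IETs and words. In \S\ref{sec:DC}, we define tameness and compare it with other Diophantine conditions. The doubling scheme is carried out in \S\ref{sec:jets}. In \S\ref{sec:measure}, we construct invariant measures for the extended branches. The main theorems are proved in \S\ref{sec:proofs}.

\section{Interval exchange transformations (IET)}\label{sec:IET}
We take the intervals $I_\alpha=[l_\alpha,r_\alpha]$ and $J_\alpha$ to be closed. When we iterate $T_0$, we regard it as the bijection of $[0,1)$ acting by $x\mapsto x+w_\alpha$ on $[l_\alpha,r_\alpha)$, and similarly for $T$. By irreducibility, the first interval is translated to the right and the last one to the left.

The IET $T_0$ satisfies \emph{Keane's condition} if $T_0^nl_\alpha\neq l_\beta$ whenever $n\geq1$ and $l_\beta\neq0$. Then every forward orbit is dense \cite{Ke}. In particular, a continuous function $u$ with $\Delta u=0$ is constant.

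\subsection{Rauzy--Veech induction}\label{sec:RV}
We use only the following standard fact, see \cite{Vi}. If $T_0$ satisfies Keane's condition, then there are arbitrarily small $\ell>0$ for which the first return map of $T_0$ to $[0,\ell)$ is an irreducible exchange of $d$ intervals with translation vector
\[
b=Qw,\qquad Q\in SL(\Z^{\A}).
\]
Note that $0<|b_\alpha|<\ell$ for every $\alpha$, and that some $b_\beta$ is positive.

\subsection{Words}
Let $T$ be an analytic GIET linearized by a homeomorphism, with $T_0$ satisfying Keane's condition. Conditions (ii) and (iii) of Theorem~\ref{thm:main1} persist when $\vep$ decreases. Put $\Omega_\vep=\bigcup_\alpha\big(J^\vep_\alpha\cup T_\alpha(J^\vep_\alpha)\big)$.

\begin{lemma}\label{lem:words}
For small $\vep$, every point of $\Omega_\vep\setminus\Int J$ is mapped into $\Int J$ by one of four fixed letters. Moreover, for every $y\in\Omega_\vep$ and every non-empty open set $K\subset J$, some $\vep$-word is defined at $y$ and maps it into $K$.
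\end{lemma}
\begin{proof}
Consider the letters $T_\alpha$ for which $J_\alpha$ contains an endpoint of $J$, and the letters $T_\alpha^{-1}$ for which $T_\alpha(J_\alpha)$ contains an endpoint of $J$. By irreducibility, each of these four letters maps the corresponding endpoint into $\Int J$. The first claim follows by continuity. For the second claim, move $y$ into $\Int J$ and follow its dense forward $T$-orbit.
\end{proof}

\section{Diophantine conditions for IETs}\label{sec:DC}
In this section, we introduce the a priori estimate on which the doubling scheme relies. We need it both for IETs and for translations with overlapping domains.

\subsection{Tame systems of translations}
A \emph{system of translations} on a compact interval $B$ is a finite family of numbers $w_\alpha$ and non-degenerate compact intervals $B_\alpha$ such that $B_\alpha\subset B$ and $B_\alpha+w_\alpha\subset B$. We put $\Delta_\alpha u(x)=u(x+w_\alpha)-u(x)$ for $x\in B_\alpha$. On any compact interval we use the submultiplicative norm
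\[
\|u\|_s=\sum_{0\leq j\leq s}\frac{\sup|D^ju|}{j!}.
\]
We also write $\|\Delta u\|_s=\max_\alpha\|\Delta_\alpha u\|_s$ and $\osc u=\max_Bu-\min_Bu$.

\begin{definition}
A system of translations is \emph{tame} if there are an integer $s\geq1$ and a constant $C_0$ such that
\begin{equation}\label{eq:tame}
\osc u\leq C_0\|\Delta u\|_s\quad\text{for all real }u\in C^\infty(B).
\end{equation}
An IET is \emph{tame} if it satisfies Keane's condition and the system $(I_\alpha,w_\alpha)_{\alpha\in\A}$ is tame.
\end{definition}

\begin{lemma}\label{lem:tameDC}
Every tame IET satisfies \eqref{DC}.
\end{lemma}
\begin{proof}
For $u(x)=\cos\xi x$ with $\xi\geq2\pi$, we have $\osc u=2$ and $\|\Delta u\|_s\leq(s+1)\xi^s\max_\alpha|e^{i\xi w_\alpha}-1|$.
\end{proof}

For overlapping domains there is a converse. We denote by $\|t\|_{\Z}$ the distance from $t$ to $\Z$.

\begin{lemma}\label{lem:overlap}
Let $0<|b_\alpha|<\ell$ for $\alpha\in\A$, let $a=b_\beta>0$, and suppose that
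\begin{equation}\label{eq:SD}
\max_\alpha\|k\,b_\alpha/a\|_{\Z}\geq c\,k^{-\tau}\quad\text{for all integers }k\geq1.
\end{equation}
Then the translations $b_\alpha$ with domains $B_\alpha=B\cap(B-b_\alpha)$ form a tame system on $B=[-3\ell,3\ell]$.
\end{lemma}
\begin{proof}
Take an integer $s\geq\tau+2$ and $\chi\in C_c^\infty((-a,a))$ with $\sum_k\chi(x-ka)=1$. The function $\tilde u(x)=\sum_k(\chi u)(x-ka)$ is smooth and $a$-periodic. On $B$,
\[
\tilde u(x)-u(x)=\sum_k\chi(x-ka)\big(u(x-ka)-u(x)\big).
\]
Each difference that occurs here is a sum of boundedly many translates of $\pm\Delta_\beta u$. Hence $\|\tilde u-u\|_s\leq C\|\Delta u\|_s$. Since $[0,a]\subset B_\alpha$, the periodic functions $\tilde u(\cdot+b_\alpha)-\tilde u$ have $C^s$-norm at most $C\|\Delta u\|_s$. By \eqref{eq:SD}, the $k$-th Fourier coefficient of $\tilde u$ is at most $C|k|^{\tau-s}\|\Delta u\|_s$ in modulus for $k\neq0$. Summing over $k$ gives \eqref{eq:tame}.
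\end{proof}

\subsection{Correction operators and tameness}
Roth type was defined in \cite{MMY1}. Such IETs have full measure, satisfy Keane's condition and are uniquely ergodic. We use the following two results.

\begin{theorem}[{\cite[Proposition 3.2 and Theorem 3.10]{MMY2}}]\label{thm:MMY}
Let $T_0$ be of Roth type. There is a closed subspace $E\subset C^2(\sqcup_\alpha I_\alpha)$ containing $\Delta(C^\infty(I))$, namely the kernel of the boundary operator, with the following property. There are bounded linear operators $V$ and $\Lambda$ on $E$, with values in $C^0(I)$ and in the piecewise constant functions respectively, such that $\varphi=\Delta V\varphi+\Lambda\varphi$.
\end{theorem}

\begin{theorem}[{\cite[Theorems 5.6 and 6.8]{FK}}]\label{thm:FK}
Let $T_0$ satisfy the FFDC.
\begin{itemize}
\item[(a)] For every $n\geq1$ there are bounded linear operators $V$ and $\Lambda$ on $C^{n+1}(\sqcup_\alpha I_\alpha)$, with values in $C^{n-1}(I)$ and in the piecewise polynomials of degree at most $n$ respectively, such that $\varphi=\Delta V\varphi+\Lambda\varphi$.
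\item[(b)] For $\varphi\in C^\infty(\sqcup_\alpha I_\alpha)$, the equation $\Delta u=\varphi$ has solutions in $C^m(I)$ for every $m$ if and only if $\mathfrak f_{\bar t}(\varphi)=0$ for all $\bar t\in\mathscr{TF}$.
\end{itemize}
\end{theorem}

\begin{proposition}\label{prop:Roth}
If $T_0$ is of Roth type or satisfies the FFDC, then it is tame with $s=2$.
\end{proposition}
\begin{proof}
Take $V,\Lambda$ from Theorem~\ref{thm:MMY}, or from Theorem~\ref{thm:FK}(a) with $n=1$. Let $u\in C^\infty(I)$ and $\varphi=\Delta u$. Then $\Delta(u-V\varphi)=\Lambda\varphi$ belongs to the finite-dimensional space $\operatorname{range}(\Lambda)\cap\Delta(C^0(I))$. The operator $\Delta$ is injective on $C^0(I)$ modulo constants, so its inverse is bounded on this space. Therefore $\osc(u-V\varphi)\leq C\|\varphi\|_2$, and \eqref{eq:tame} follows.
\end{proof}

\section{Analyticity of smooth conjugacies}\label{sec:jets}
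In this section, we prove the following quantitative version of Theorem~\ref{thm:main2}.

\begin{theorem}\label{thm:jets}
Let $(B_\alpha,w_\alpha)$ be a tame system on $B$, with $s$ as in \eqref{eq:tame}. Let $h\in C^\infty(B)$ with $Dh>0$. Suppose that
\[
h(x+w_\alpha)=F_\alpha(h(x))\quad\text{for }x\in B_\alpha,
\]
where $F_\alpha$ is holomorphic and bounded by $A$ on the complex $\rho$-neighbourhood of $h(B_\alpha)$. Then there is $r_\infty>0$ such that
\[
\sup_B|D^kh|\leq k!\,r_\infty^{1-k}\quad\text{for all }k\geq2.
\]
In particular, $h$ is real-analytic. The number $r_\infty$ depends only on the system, on $\rho$ and $A$, and on upper bounds for $\|h\|_{2s+1}$ and $\sup(1/Dh)$.
\end{theorem}

Throughout this section, constants depend only on the data listed in the theorem. They never depend on $n$, $k$ or $r$.

\subsection{First step: cohomological equations for jets}
Put $a_k=D^kh/k!$, so that $Da_k=(k+1)a_{k+1}$. Fix $n\geq2$ and consider the following formal power series in $z$, whose coefficients are smooth functions of $x\in B$:
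\[
P=\sum_{0\leq k\leq n}a_kz^k,\qquad R=\sum_{k>n}a_kz^k,\qquad U=\frac{R}{P_z}=\sum_{k>n}U_kz^k.
\]
Here $P_z=\partial_zP$, which is invertible because $a_1>0$. We set $U_n=0$ and write $[z^k]f$ for the $k$-th coefficient of a series $f$.

Fix $\alpha$ and write $F=F_\alpha$ and $f^+(x,z)=f(x+w_\alpha,z)$ for $x\in B_\alpha$. Let
\[
F(P)=\sum_{m\geq0}\frac{F^{(m)}(a_0)}{m!}(P-a_0)^m,\qquad E=F(P)-P^+.
\]

\begin{lemma}\label{lem:identities}
For $n<k\leq2n$, we have
\begin{align}
\Delta_\alpha U_k&=[z^k]\big(E/P_z^+\big)&&\text{on }B_\alpha,\label{eq:coh}\\
kU_k&=DU_{k-1}+Da_n\cdot[z^{k-1-n}](1/P_z)&&\text{on }B.\label{eq:mean}
\end{align}
\end{lemma}
\begin{proof}
Take Taylor series in the conjugacy equation, one-sided at the ends of $B_\alpha$. This gives $P^++R^+=F(P+R)$. Since $R=O(z^{n+1})$,
\[
R^+=E+F'(P)R+O(z^{2n+2}).
\]
In particular $E=O(z^{n+1})$, and so $F'(P)P_z-P_z^+=\partial_zE=O(z^n)$. Therefore
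\[
F'(P)R=F'(P)P_zU=P_z^+U+O(z^{2n+1}).
\]
Substituting $R^+=P_z^+U^+$ and dividing by $P_z^+$, we obtain \eqref{eq:coh}.

Let $\mathcal D=\partial_x-\partial_z$. Then $\mathcal D(P+R)=0$ and $\mathcal DP=Da_n\cdot z^n$. Hence $\mathcal DR=-Da_n\cdot z^n$ and $\mathcal DP_z=O(z^{n-1})$. Applying $\mathcal D$ to $R=UP_z$ gives
\[
\mathcal DU=-Da_n\cdot z^n/P_z+O(z^{2n}).
\]
The coefficient of $z^{k-1}$ in this identity yields \eqref{eq:mean}.
\end{proof}

\subsection{Second step: doubling the order}
Put
\[
\kappa=\min\Big\{1,\frac1{2\|1/a_1\|_s}\Big\},\qquad r_*=\min\Big\{1,\frac{\rho}{4(\|a_1\|_s+1)}\Big\}.
\]
We call a pair $(n,r)$, with $n\geq2$ and $0<r\leq r_*$, \emph{admissible} if
\begin{equation}\label{eq:adm}
\|a_k\|_s\,r^{k-1}\leq\kappa k^{-3}\quad\text{for }2\leq k\leq n.
\end{equation}

\begin{lemma}\label{lem:double}
There is $C_1\geq1$ such that, for every admissible pair $(n,r)$,
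\[
\|a_k\|_s\leq C_1n^sr^{-k-s}\quad\text{for }n<k\leq2n-s.
\]
\end{lemma}
\begin{proof}
For $f=\sum_kf_kz^k$, let $|f|_r=\sum_k\|f_k\|_sr^k$. This is a Banach algebra norm. By \eqref{eq:adm},
\[
|P-a_0|_r\leq\rho/4,\qquad|P_z-a_1|_r\leq\kappa.
\]
By the choice of $\kappa$, a geometric series gives $|1/P_z|_r\leq2\|1/a_1\|_s$. The same bounds hold for $P^+$ on $B_\alpha$.

The function $F^{(m)}/m!$ is bounded by $A(2/\rho)^m$ on the $\rho/2$-neighbourhood of $h(B_\alpha)$. Cauchy's estimates and the chain rule then give $\|F^{(m)}(a_0)/m!\|_s\leq C(2/\rho)^m$. Hence $|F(P)|_r\leq2C$. It follows that $|E/P_z^+|_r$ is bounded by a constant. In view of \eqref{eq:coh} and \eqref{eq:tame},
\begin{equation}\label{eq:oscU}
\osc U_k\leq Cr^{-k}\quad\text{for }n\leq k\leq2n.
\end{equation}

To bound the mean value of $U_k$, we integrate \eqref{eq:mean} over $B$. Since $s\geq1$, \eqref{eq:adm} gives $\sup|Da_n|\leq r^{1-n}$. Thus, for $n<k\leq2n$,
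\[
\Big|\int_BU_k\,dx\Big|\leq\osc U_{k-1}+Cr^{1-n}r^{-(k-1-n)}\leq Cr^{-k}.
\]
Together with \eqref{eq:oscU}, this gives $\sup|U_k|\leq Cr^{-k}$. As $R=UP_z$,
\[
\sup|a_k|\leq\sum_{n<j\leq k}\sup|U_j|\,\sup\big|[z^{k-j}]P_z\big|\leq Cr^{-k}|P_z|_r\leq Cr^{-k}
\]
for $n<k\leq2n$.

Finally, $D^ja_k/j!=\binom{k+j}{j}a_{k+j}$. If $k\leq2n-s$ and $j\leq s$, then $k+j\leq2n$ and the binomial coefficient is at most $(2n)^s$. Summing over $j\leq s$ completes the proof.
\end{proof}

\subsection{Third step: convergence of the radii}
\begin{proof}[Proof of Theorem~\ref{thm:jets}]
Let $(n,r)$ be admissible with $n>s$, and put
\[
\theta=\frac{\kappa r^{s+1}}{8C_1n^{s+3}}<1,\qquad r'=r\theta^{1/n}.
\]
We claim that $(2n-s,r')$ is admissible. For $k\leq n$, the required inequality follows from $r'<r$. For $n<k\leq2n-s$, we have $k-1\geq n$, so Lemma~\ref{lem:double} gives
\[
\|a_k\|_s(r')^{k-1}\leq C_1n^sr^{-s-1}\theta=\kappa(2n)^{-3}\leq\kappa k^{-3}.
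\]

Let $n_j=s+2^j$, so that $n_{j+1}=2n_j-s$. Choose $r_0$ such that $(n_0,r_0)$ is admissible. This choice involves only the derivatives of $h$ of order at most $2s+1$. By the claim, we obtain admissible pairs $(n_j,r_j)$ for which $L_j=-\log r_j$ satisfies
\[
L_{j+1}=\Big(1+\frac{s+1}{n_j}\Big)L_j+\frac{\log(8C_1n_j^{s+3}/\kappa)}{n_j}.
\]
Since $\sum_j(\log n_j)/n_j<\infty$, the sequence $(L_j)$ is bounded. Hence $r_\infty=\inf_jr_j>0$, and \eqref{eq:adm} gives $\sup|a_k|\leq r_\infty^{1-k}$ for every $k\geq2$.
\end{proof}

\section{Invariant measures for the extended branches}\label{sec:measure}
In this section, $T_0$ is uniquely ergodic and satisfies Keane's condition, and $T$ is an analytic GIET linearized by a homeomorphism $h$. We show that each of the conditions (ii) and (iii) forces \eqref{eq:conj} to hold beyond the ends of the exchanged intervals.

We call a finite Borel measure $\mu$ on a neighbourhood of $J$ \emph{invariant for the extended branches} if $\mu(J)>0$ and, for each $\alpha$, we have $\mu(T_\alpha S)=\mu(S)$ for all Borel subsets $S$ of some neighbourhood of $J_\alpha$.

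\subsection{Commuting branches}
\begin{lemma}\label{lem:Folner}
If the branches of $T$ commute, then there is a measure invariant for the extended branches.
\end{lemma}
\begin{proof}
Take $\vep$ small and $x_0\in\Int J$. Let $O_n\subset\Omega_\vep$ be the set of images of $x_0$ under $\vep$-words of length at most $n$.

Suppose that two words $g_1,g_2$ are defined at $x_0$ and have the same total exponent in each $T_\alpha$. Then $g_2\circ g_1^{-1}$ is balanced and defined at $g_1(x_0)$, so $g_1(x_0)=g_2(x_0)$. Hence $\#O_n\leq(2n+1)^d$. Consequently, $\#O_{n+1}/\#O_{n-1}\to1$ along a subsequence. Let $\mu$ be a weak limit, along this subsequence, of the uniform probability measures on $O_n$.

Both sets $T_\alpha(O_n\cap J^\vep_\alpha)$ and $O_n\cap T_\alpha(J^\vep_\alpha)$ contain $O_{n-1}\cap T_\alpha(J^\vep_\alpha)$ and are contained in $O_{n+1}$. Therefore $\int f\circ T_\alpha\,d\mu=\int f\,d\mu$ for every continuous $f$ with compact support in $T_\alpha(J^\vep_\alpha)$. This is the required invariance.

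By Lemma~\ref{lem:words}, $\#(O_n\setminus J)\leq4\,\#(O_{n+1}\cap J)$. Since $J$ is closed, it follows that $\mu(J)\geq1/5$.
\end{proof}

\subsection{Absence of limit cycles}
\begin{lemma}\label{lem:cycles}
If $T$ has no $\vep$-limit cycle for some $\vep>0$, then there is a measure invariant for the extended branches.
\end{lemma}
\begin{proof}
We may assume that $\vep$ is small. Fix a compact interval $J'\subset\bigcup_\alpha J_\alpha^\vep$ containing $J$ in its interior. Let $K\subset J$ be a non-degenerate compact interval. A \emph{copy} of $K$ is an interval $g(K)$, where $g$ is an $\vep$-word whose domain contains $K$.

We claim that the lengths of the copies of $K$ contained in $J'$ are bounded away from zero. Otherwise, some copies $g_n(K)$ converge to a point $y\in J'$. By Lemma~\ref{lem:words}, there is a word $f$ with $f(y)\in\Int K$. For large $n$, the word $f\circ g_n$ maps $K$ into $\Int K$. It therefore has a fixed point and is not the identity. By analyticity, this fixed point is isolated, contrary to our assumption.

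For a compact interval $L\subset J'$, let $N_K(L)$ be the maximal number of pairwise disjoint copies of $K$ in $L$. It is finite by the claim, and it has the following properties.
\begin{itemize}
\item[(a)] If $L\subset J^\vep_\alpha$ and $T_\alpha L\subset J'$, then $N_K(T_\alpha L)=N_K(L)$. Indeed, letters map copies to copies.
\item[(b)] If $L$ is cut at a point into $L_1$ and $L_2$, then
\[
|N_K(L)-N_K(L_1)-N_K(L_2)|\leq1.
\]
Indeed, at most one member of a disjoint family contains the cutting point.
\item[(c)] $N_K(J')\leq3N_K(J)+2$. This follows from (a) and (b), since each of the two end pieces of $J'$ outside $\Int J$ is mapped into $J$ by a letter.
\item[(d)] $N_K(J)\to\infty$ as $K$ shrinks to a point whose forward $T$-orbit stays in $\Int J$. Indeed, this orbit is infinite.
\end{itemize}

Let $p$ be the left endpoint of $J$. Define $Y_K(y)=N_K([p,y])/N_K(J)$ for $y\geq p$, and $Y_K(y)=-N_K([y,p])/N_K(J)$ for $y<p$. These functions are non-decreasing on $J'$ and uniformly bounded by (c). By Helly's theorem, they converge pointwise to a non-decreasing function $Y$ along some sequence of intervals $K$ as in (d).

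By (a), (b) and (d), the function $Y\circ T_\alpha-Y$ is constant on a neighbourhood of $J_\alpha$. Moreover, $Y$ increases by $1$ across $J$. The Stieltjes measure $dY$ on $\Int J'$ has the required properties.
\end{proof}

\subsection{Extension of the conjugacy}
\begin{proposition}\label{prop:extend}
Suppose that there is a measure $\mu$ invariant for the extended branches. Then, for some $\eta>0$, the map $h$ extends to an increasing homeomorphism defined on $(-\eta,1+\eta)$ such that
\begin{equation}\label{eq:ext}
T_\alpha(h(x))=h(x+w_\alpha)\quad\text{whenever }\operatorname{dist}(x,I_\alpha)<\eta.
\end{equation}
\end{proposition}
\begin{proof}
The restriction of $\mu$ to $h([0,1))$ is $T$-invariant. By unique ergodicity, it is a multiple of $h_*\mathrm{Leb}$, so it has no atoms. A branch maps $h(1)$ to an interior point of $J$, so $h(1)$ is not an atom either. Since $\mu(J)>0$, we can normalize $\mu$ so that $\mu|_J=h_*\mathrm{Leb}$.

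Near each endpoint of $J$, the measure $\mu$ is the pull-back by a branch of its restriction to an open subset of $J$. Hence $\mu$ is non-atomic and has full support on a neighbourhood of $J$. Its distribution function $Y$, normalized by $Y(h(0))=0$, is thus a homeomorphism of this neighbourhood which extends $h^{-1}$. By invariance, $Y\circ T_\alpha-Y$ is constant near $J_\alpha$, and the constant is $w_\alpha$. The map $Y^{-1}$ is the required extension.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}
In this final section, we combine the results of \S\ref{sec:jets} and \S\ref{sec:measure}. We need the following theorem.

\begin{theorem}[Fayad--Khanin \cite{FaKh}]\label{thm:FaKh}
Let $f_1,\ldots,f_d$ be commuting orientation-preserving $C^\infty$-diffeomorphisms of the circle. Suppose that their rotation numbers satisfy $\max_i\|k\theta_i\|_{\Z}\geq ck^{-\tau}$ for some $c,\tau>0$ and all integers $k\geq1$. Then a single $C^\infty$-diffeomorphism conjugates every $f_i$ to the rotation by $\theta_i$.
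\end{theorem}

\subsection{Linearization}
\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Apply Theorem~\ref{thm:jets} to the system $(I_\alpha,w_\alpha)$ with $F_\alpha=T_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Assume (i). Then \eqref{eq:ext} holds for some $\eta>0$ by analytic continuation. For small $\vep$, each $\vep$-word is therefore conjugate by $h$ to a restriction of a translation. This translation is trivial if the word is balanced, and a translation has no isolated fixed points. This gives (ii) and (iii).

Conversely, assume (ii) or (iii). By Lemmas~\ref{lem:Folner} and~\ref{lem:cycles} and Proposition~\ref{prop:extend}, the homeomorphism $h$ extends so that \eqref{eq:ext} holds.

\smallskip
\textbf{Step 1. Return maps with large domains.}
Let $x\in[0,1)$, $n\geq0$ and $t=T_0^nx-x$. Translations preserve distances, so we can apply \eqref{eq:ext} along the orbit of $x$. We obtain a real-analytic diffeomorphism $g$, which is a composition of extended branches, such that
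\begin{equation}\label{eq:orbit}
h(y+t)=g(h(y))\quad\text{for }|y-x|<\eta.
\end{equation}

Choose $\ell<\min\{1,\eta/10\}$ and $b=Qw$ as in \S\ref{sec:RV}. Apply \eqref{eq:orbit} to the first returns to $[0,\ell)$. This gives real-analytic diffeomorphisms $F_\alpha$ with
\begin{equation}\label{eq:F}
h(y+b_\alpha)=F_\alpha(h(y))\quad\text{for }|y|<9\eta/10.
\end{equation}
Fix $\beta$ with $a=b_\beta>0$. Since $Q$ is unimodular, each $w_\alpha$ is an integer combination of the coordinates of $b$. Hence \eqref{DC}, applied to $\xi=2\pi k/a$, implies \eqref{eq:SD} with a new constant $c$.

\smallskip
\textbf{Step 2. Smoothness near $0$.}
Let $W=(-\eta/2,\eta/2)$ and let $\pi:W\to\R/a\Z$ be the projection. We equip $\R/a\Z$ with the charts $\pi(y)\mapsto h(y)$, where $y$ ranges over an open subinterval of $W$ of length less than $a$. By \eqref{eq:F}, the transition maps are iterates of $F_\beta^{\pm1}$. We thus obtain a real-analytic circle $\mathcal C$.

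The maps $\pi(y)\mapsto\pi(y+b_\alpha)$ commute and have rotation numbers $b_\alpha/a$. They are analytic diffeomorphisms of $\mathcal C$, because in suitable charts they are given by $F_\alpha$. By Theorem~\ref{thm:FaKh}, a $C^\infty$-diffeomorphism $\Phi:\mathcal C\to\R/\Z$ conjugates them to the rotations by $b_\alpha/a$.

The homeomorphism of $\R/\Z$ induced by $y\mapsto\Phi(\pi(ay))$ commutes with these rotations. By \eqref{eq:SD}, one of them is irrational, so this homeomorphism is itself a rotation. Thus $\pi$ is a local $C^\infty$-diffeomorphism from $W$ to $\mathcal C$. By the definition of the charts, $h$ is a $C^\infty$-diffeomorphism on $W$.

\smallskip
\textbf{Step 3. Analyticity.}
By \eqref{eq:F} and Lemma~\ref{lem:overlap}, Theorem~\ref{thm:jets} applies to $h$ on $B=[-3\ell,3\ell]\subset W$. Hence $h$ is an analytic diffeomorphism on $B$.

The orbit of each $x\in[0,1)$ enters $\Int B$. By \eqref{eq:orbit}, we have $h=g^{-1}\circ h(\cdot+t)$ near $x$, with $x+t\in\Int B$. So $h$ is an analytic diffeomorphism near $x$. The same holds near $x=1$, by \eqref{eq:ext} for the last interval. This proves (i).
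\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
By Proposition~\ref{prop:Roth} and Lemma~\ref{lem:tameDC}, both Theorems~\ref{thm:main1} and~\ref{thm:main2} apply to $T_0$.

If $h$ is a $C^\infty$-diffeomorphism, then it is analytic. Let $(p,q)\supset I$ be the maximal interval to which it continues analytically. By the identity theorem, \eqref{eq:conj} holds whenever $x$ and $x+w_\alpha$ lie in $(p,q)$. Choose $\alpha$ with $w_\alpha>0$. The function $T_\alpha(h(x-w_\alpha))$ continues $h$ to $(p,q+w_\alpha)$, so $q=+\infty$. Similarly, $p=-\infty$. Thus
\[
T_\alpha\circ T_\beta\circ h=h(\cdot+w_\alpha+w_\beta)=T_\beta\circ T_\alpha\circ h\quad\text{on }\R.
\]
Since $h(\R)$ contains an interval, \eqref{eq:comm} follows by analyticity.

Conversely, every balanced word in commuting diffeomorphisms of $\R$ is the identity, so Theorem~\ref{thm:main1} applies.
\end{proof}

\subsection{Optimality}
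\begin{proof}[Proof of Theorem~\ref{thm:main3}]
Let $T_0$ satisfy the FFDC, let $n\geq\max\{m,3\}$, and take $V,\Lambda$ from Theorem~\ref{thm:FK}(a). Piecewise polynomials are dense in $C^{n+1}(\sqcup_\alpha I_\alpha)$. Hence there is a finite-dimensional space $\mathcal W$ of piecewise polynomials which $\Lambda$ maps isomorphically onto its range.

Among piecewise polynomials of degree at most $N$, those of the form $\Delta u$ with $u$ a polynomial have codimension $(d-1)(N+1)$. For large $N$, we can therefore choose a piecewise polynomial $q^0$ of degree at most $N$ such that $\Lambda q^0=0$ and $q^0$ is not of this form.

For small $v\in C^{n-1}(I)$, let $y_v$ solve $y''+vy/2=0$ with $y(0)=1$ and $y'(0)=0$. Put $h_v(x)=\int_0^xy_v^{-2}$. Then $h_v$ is a $C^{n+2}$-diffeomorphism depending smoothly on $v$, its Schwarzian derivative is $Sh_v=v$, and $h_0=\mathrm{id}$. For a piecewise polynomial $q=(q_\alpha)$, define $G(q,v)\in C^{n+1}(\sqcup_\alpha I_\alpha)$ by
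\[
G(q,v)=(q_\alpha\circ h_v)(Dh_v)^2\quad\text{on }I_\alpha.
\]
Consider the equations
\[
v=VG(tq^0+p,v),\qquad\Lambda G(tq^0+p,v)=0,\qquad p\in\mathcal W.
\]
Their linearization in $(p,v)$ at $t=0$, $p=0$, $v=0$ is the isomorphism $(p,v)\mapsto(v-Vp,\Lambda p)$. The implicit function theorem gives solutions $(p_t,v_t)$ for small $t$, with $p_t/t\to0$ and $v_t/t\to Vq^0$ as $t\to0$. Write $q_t=tq^0+p_t$ and $H_t=h_{v_t}$. Then $\Delta v_t=G(q_t,v_t)$.

Let $T^t$ be the map with branches $T^t_\alpha(y)=H_t(H_t^{-1}(y)+w_\alpha)$ on $H_t(I_\alpha)$. By the chain rule for the Schwarzian derivative,
\[
(ST^t_\alpha\circ H_t)(DH_t)^2=\Delta_\alpha v_t=(q_{t,\alpha}\circ H_t)(DH_t)^2.
\]
Hence $ST^t_\alpha=q_{t,\alpha}$, so $T^t_\alpha$ is a quotient of two entire solutions of $y''+q_{t,\alpha}y/2=0$. Thus $T^t$ is an analytic GIET linearized by $H_t$. As $t\to0$, we have $q_t\to0$ and $H_t\to\mathrm{id}$ in $C^5$. So the branches converge to translations uniformly on a fixed complex neighbourhood of $I$.

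Suppose that $H_t\in C^\infty$ along a sequence of non-zero $t\to0$. By Proposition~\ref{prop:Roth} and Theorem~\ref{thm:jets} with $s=2$, these maps are bounded in every $C^k$. Hence $H_t\to\mathrm{id}$ in $C^\infty$, and $\Delta(v_t/t)\to q^0$ in $C^\infty$. Since $D^{N+1}q^0=0$, \eqref{eq:tame} gives $\osc D^{N+1}(v_t/t)\to0$. It follows that the uniform limit $Vq^0$ of $v_t/t$ is a polynomial. But $q^0=\Delta Vq^0$, which contradicts the choice of $q^0$. Therefore $H_t\notin C^\infty$ for all small $t\neq0$.
\end{proof}

\subsection{Cohomological equations and flows}
\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $u\in C^\infty(I)$ solve $\Delta u=\varphi$. For $k\geq1$, the mean value of $D^ku$ is at most $\osc D^{k-1}u$ in modulus. Since $\Delta$ commutes with $D$, \eqref{eq:tame} and Cauchy's estimates give
\[
\sup|D^ku|\leq C_0\big(\|D^k\varphi\|_s+\|D^{k-1}\varphi\|_s\big)\leq C^{k+1}k!.
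\]
Thus $u$ is analytic. Continuous solutions are unique up to a constant, so the second statement follows from the first, Theorem~\ref{thm:FK}(b) and Proposition~\ref{prop:Roth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Near a saddle $\sigma$, a primitive of the closed form $\imath_X\omega$ is a smooth first integral with a non-degenerate critical point. Its Taylor series is a formal first integral. By the Poincar\'e--Lyapunov theorem (see \cite{MM}), an analytic planar vector field which has such a formal first integral at a non-degenerate zero also has an analytic first integral with a non-degenerate critical point. By the analytic Morse lemma, this integral equals $xy$ in suitable coordinates. Then
\[
X=\beta(x,y)(x\partial_x-y\partial_y),\qquad\text{with $\beta$ analytic and }\beta(0,0)\neq0.
\]

We first make an observation. \emph{A continuous first integral near $\sigma$ which is analytic off $\sigma$ is an analytic function of $xy$.} Indeed, on a short transversal to each of the four separatrices it is an analytic function of $xy$, defined near $0$. The functions belonging to adjacent separatrices agree on one side of $0$, so all four coincide. Every orbit passing near $\sigma$, other than $\sigma$ itself, crosses one of these transversals.

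The transition maps past $\sigma$ preserve $xy$, so they extend analytically across the separatrices. Consequently, the first return map to $J$ is an analytic GIET. It is linearized by the inverse $h$ of the normalized primitive of $\imath_X\omega$ along $J$, which is a $C^\infty$-diffeomorphism. By Theorem~\ref{thm:main2}, $h$ is analytic.

Local primitives of $\imath_X\omega$ are first integrals, and every non-stationary orbit meets $\Int J$. Hence these primitives are analytic away from the saddles, and so is $\omega$. Near $\sigma$, the observation shows that a primitive has the form $g(xy)$ with $g$ analytic. Therefore $\omega=\beta^{-1}g'(xy)\,dx\wedge dy$ is analytic there as well.

Now let $Xu=f$, and write $f/\beta=\sum c_{ij}x^iy^j$ near $\sigma$. The Taylor expansion of $u$ shows that $c_{ii}=0$ for all $i$. Thus
\[
u_\sigma=\sum_{i\neq j}\frac{c_{ij}}{i-j}x^iy^j
\]
is a local analytic solution of $Xu_\sigma=f$. The integral of $f$ along an orbit arc passing near $\sigma$ is the difference of the values of $u_\sigma$ at the ends of the arc. It therefore extends analytically across the separatrix as a function of the entrance point.

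It follows that $\Delta(u\circ h)$, which is the integral of $f$ up to the first return to $J$, is piecewise analytic. By Theorem~\ref{thm:linear}, $u$ is analytic on $J$, and hence away from the saddles. Applying the observation to $u-u_\sigma$ completes the proof.
\end{proof}

\end{document}
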